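\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pp}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\bP}{\mathbf{P}}

\begin{document}
\title{The Entropy of the Coloured Range as an Invariant of Random Walks in Random Scenery}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Colour a countable group by a stationary field of entropy $h$, and run a recurrent random walk $S$ on it. The colours on the range $R_n$ carry entropy about $h\,\E|R_n|=o(n)$, so the Kolmogorov--Sinai entropy of the resulting system does not detect them. We prove that this sublinear quantity is nevertheless monotone under factor maps and, after a linear change of time, invariant under Kakutani equivalence. We assume only that $H(S_n)=O(n^a)$ and $\Pp(S_n=e)=O(n^{-b})$ for some $a<b$. In particular, for simple random walk on $\Z$ or $\Z^2$, two i.i.d.\ sceneries give Kakutani equivalent systems if and only if they have the same entropy. Austin had proved the corresponding statement for isomorphism in dimension one. On $\Z^d$, $d=1,2$, our assumption follows from a logarithmic moment of order $p>2/d$. This exponent is optimal: without the assumption, a recurrent walk in an i.i.d.\ scenery can be a Bernoulli shift.
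\end{abstract}

\noindent\texttt{Keywords}: random walk, entropy, range, recurrence, random scenery, Kakutani equivalence

\noindent\texttt{AMS subject classifications}: 37A35, 37A20, 60G50, 60B15

\section{Introduction}

Let $R_n$ be the set of sites visited by a random walk up to time $n$. Its size has been studied since Dvoretzky and Erd\H{o}s \cite{DE}; see also \cite{JP}. Its entropy was considered much later, by Benjamini, Kozma, Yadin and Yehudayoff \cite{BKYY} on lattices and by Windisch \cite{Wi} on graphs. Chen, Xie and Zhao \cite{CXZ} treated walks of finite entropy on arbitrary countable groups. They showed that $H(R_n)=o(n)$ for every recurrent walk, and that recurrence is equivalent to the same property for the edge crossing numbers. Thus the range of a recurrent walk carries only sublinear entropy. One would like to know whether entropy on this scale has an intrinsic meaning.

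Ergodic theory has a classical form of this question. Colour the sites by a stationary field of entropy $h$, called the scenery, and record at each time the step taken and the colour seen. The first $n$ observations have entropy about
\[
nH(X_1)+h\,\E|R_n|,
\]
where $X_1$ is the first step. For a recurrent walk, the entropy rate is therefore $H(X_1)$ for every scenery. Can the second term be recovered from the abstract dynamical system?

Kalikow \cite{Kal} proved that simple random walk on $\Z$ in an i.i.d.\ scenery gives a $K$-automorphism which is not loosely Bernoulli, and Rudolph \cite{Ru} extended this to asymptotically Brownian cocycles. Den Hollander and Steif \cite{HS} showed that transient walks on $\Z^d$ give Bernoulli processes. They also showed that recurrent walks do not, under a power moment condition and a further hypothesis on self-intersections. The value of $h$ was shown to be an invariant of the one-sided system by Heicklen, Hoffman and Rudolph \cite{HHR}. It is an invariant of isomorphisms that respect the walk, by Aaronson \cite{Aa} in dimension one and by Deligiannidis and Kosloff \cite{DK} in dimension two. Finally Austin \cite{Au} proved that $h$ is a full isomorphism invariant for a class of one-dimensional diffusive cocycles that includes simple random walk. To our knowledge three problems remained open: isomorphism invariance for planar or heavy-tailed walks, invariance under Kakutani equivalence for any walk, and whether recurrence alone excludes the Bernoulli property.

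We answer the first two positively, under a mild condition on the walk, and the third negatively. The proof is a single entropy inequality and uses no scaling limit. Two of its ingredients are borrowed. Cantor-like sets of times are implicit in \cite{Kal} and explicit in \cite{Au}, and concentration of measure for the steps is also used in \cite{Au}. The new ingredient is a union of many independent, very sparse Cantor sets of times. On this union the walk sees almost all of its range, even after a small fraction of the times has been corrupted, while its positions there have entropy much smaller than $\E|R_n|$. Unlike \cite{Ru,Au}, we consider only independent steps.

\section{Settings and Main Results}

Let $G$ be a countable group with identity $e$. Let $\mu$ be a probability measure whose support generates $G$, and assume that its Shannon entropy is positive and finite. Let $\Omega=G^{\Z}$, with the product measure $\Pp=\mu^{\Z}$, the shift $\theta$ and the coordinates $X_n$. Define $S_0=e$ and $S_n=S_{n-1}X_n$, and put
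\[
R_n=\{S_0,\dots,S_n\},\qquad r_n=\E|R_n|,\qquad u_n=\Pp(S_n=e),\qquad g_n=\sum_{k=0}^n u_k .
\]
For real $t\ge0$ we write $r_t=r_{\lfloor t\rfloor}$. Intervals of time consist of integers.

A \emph{scenery} is an ergodic measure-preserving action of $G$ on a standard probability space $(Y,\eta)$. A \emph{colouring} is a measurable map $\alpha$ from $Y$ to a finite set. It gives the stationary field $\xi(x)=\alpha(x^{-1}y)$, $x\in G$, whose restriction to a set $F$ is denoted by $\xi_F$. Put
\[
h(\alpha)=\inf_F\frac{H(\xi_F)}{|F|},\qquad h(Y)=\sup_\alpha h(\alpha),
\]
where $F$ runs over the finite nonempty subsets of $G$. A group that carries a recurrent walk is amenable, by Lemma \ref{l:range}(b) below, and $h(Y)$ is then the usual entropy of the action \cite{DFR}. By an \emph{i.i.d.\ scenery} we mean the shift action on $(\mathsf A^G,\pi^G)$ with $\mathsf A$ finite. Its entropy is $H(\pi)$.

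The \emph{random walk in the scenery $Y$} is the transformation
\[
T_Y(\omega,y)=(\theta\omega,\,X_1(\omega)^{-1}y)
\]
of $\Omega\times Y$, with the invariant measure $\bP=\Pp\times\eta$. It is ergodic by the random ergodic theorem \cite{Kak}. A recurrent walk visits every site. So for a recurrent walk in an i.i.d.\ scenery, $T_Y$ is isomorphic to the shift on the process $Z_n=(X_n,\xi(S_n))$, $n\in\Z$, where $\xi$ is the i.i.d.\ field itself.

Let $(T,\bP)$ and $(T',\bP')$ be ergodic systems, and write $T_A$ for the first return map to $A$, with the normalized measure. We call $T'$ a \emph{Kakutani factor of $T$ with ratio $\lambda$} if $T'_{A'}$ is a factor of $T_A$ for some sets with $\bP(A)=\lambda\bP'(A')>0$. Then $n$ steps of $T$ correspond to about $\lambda n$ steps of $T'$. An ordinary factor has ratio $1$. The systems are \emph{Kakutani equivalent} if $T_A$ and $T'_{A'}$ are isomorphic for some $A$ and $A'$ of positive measure. A system of finite positive entropy is \emph{loosely Bernoulli} if it is Kakutani equivalent to the fair two-shift \cite{ORW}.

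Our main result compares two walks, possibly on different groups. Objects attached to the second walk carry a prime.

\begin{thm}\label{t:main}
Let $S$ and $S'$ be recurrent random walks such that, for some $0<a<b$,
\[
H(S_n)+H(S'_n)=O(n^a)\quad\text{and}\quad u'_n=O(n^{-b}).
\]
Suppose that $T'_{Y'}$ is a Kakutani factor of $T_Y$ with ratio $\lambda$. Then, for all real numbers $\overline h>h(Y)$ and $\underline h<h(Y')$,
\[
\underline h\; r'_{\lambda n}\le \overline h\; r_n\qquad\text{for all large } n .
\]
\end{thm}

For a single walk the hypothesis reads
\begin{equation}\label{e:H}
H(S_n)=O(n^a)\quad\text{and}\quad \Pp(S_n=e)=O(n^{-b})\qquad\text{for some } 0<a<b,
\end{equation}
and we obtain the following classification.

\begin{thm}\label{t:class}
Let $S$ be recurrent and satisfy \eqref{e:H}. Let $Y$ and $Y'$ be sceneries on $G$.
\begin{enumerate}
\item[(1)] If $T_{Y'}$ is a factor of $T_Y$, then $h(Y')\le h(Y)$. If the two systems are Kakutani equivalent, then $h(Y')=h(Y)$.
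\item[(2)] For i.i.d.\ sceneries the following are equivalent: $T_Y$ and $T_{Y'}$ are isomorphic; they are Kakutani equivalent; $h(Y)=h(Y')$.
\item[(3)] If $h(Y)>0$, then $T_Y$ is not loosely Bernoulli.
\end{enumerate}
\end{thm}

On lattices, condition \eqref{e:H} is very weak, and it is nearly the best possible.

\begin{thm}\label{t:lattice}
Let $G=\Z^d$ with $d\in\{1,2\}$, and put $m_p=\E\ln^p(1+|X_1|)$.
\begin{enumerate}
\item[(1)] If $m_p<\infty$ for some $p>2/d$, then \eqref{e:H} holds.
\item[(2)] There is a symmetric recurrent walk such that $T_Y$ is a Bernoulli shift of entropy $H(X_1)$ for every i.i.d.\ scenery $Y$. It can be chosen with $m_p<\infty$ for all $p<2$ if $d=1$, and with $m_1<\infty$ if $d=2$.
\end{enumerate}
\end{thm}

For the walks in (2), all i.i.d.\ sceneries give isomorphic systems. We do not know what happens when $d=1$ and one assumes only $m_2<\infty$.

Sections \ref{s:main}--\ref{s:lattice} contain the proofs of the three theorems. In Section \ref{s:rel} we compute the invariant for walks of finite variance and give a characterization of recurrence.

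\section{Proof of Theorem \ref{t:main}}\label{s:main}

We need five lemmas. The first collects facts about the range. Part (d) is contained in \cite[Theorem 2.3]{CXZ}, and we include a short proof. Let $\ell_n(x)$ be the number of visits to $x$ during $[0,n]$.

\begin{lem}\label{l:range}
Let $S$ be recurrent.
\begin{enumerate}
\item[(a)] The sequence $r_n/(n+1)$ is non-increasing, and $n+1\le r_ng_n\le 2n+1$. In particular $r_n=o(n)$.
\item[(b)] $\E|R_nF|\le(1+o(1))r_n$ for every finite $F\subset G$.
\item[(c)] For $0<\kappa<1$ and all large $n$, $\;\E\#\{x\in R_n:\ell_n(x)\le\kappa g_n\}\le4\sqrt\kappa\,r_n$.
\item[(d)] $H(R_n)=o(n)$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $q_0=1$ and $q_t=\Pp(S_t\notin R_{t-1})$, so that $r_n=\sum_{t\le n}q_t$. Dropping $S_0$ from the list of earlier positions shows that $q_t\le q_{t-1}$. Hence $r_n/(n+1)$ is non-increasing, and the last $k$ terms of the sum add up to at most $kr_n/(n+1)$. In (a)--(c) we apply the Markov property at the first visit to each site of $R_n$.

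(a) Such a site receives on average at most $g_n$ visits by time $n$, and at least $g_n$ visits by time $2n$.

(b) For $f\in G$ and $k\le n$,
\[
\E\#\{x\in R_n:xf\notin R_n\}\le\Big(\frac{k}{n+1}+\Pp(f\notin R_k)\Big)r_n .
\]
Sum over $f\in F$, and let $n\to\infty$ and then $k\to\infty$.

(c) Let $\tau_1,\tau_2,\dots$ be the lengths of the excursions from $e$. On average $g_n$ of them begin by time $n$, and the lengths of these, each truncated at $n$, sum to at most $2n$. Wald's identity gives $\E(\tau_1\wedge n)\le2n/g_n$. With $k=\lfloor\kappa g_n\rfloor$, Markov's inequality gives
\[
\Pp(\tau_1+\dots+\tau_k>\sqrt\kappa\,n)\le2\sqrt\kappa .
\]
So a site first visited by time $(1-\sqrt\kappa)n$ has $\ell_n(x)\le k$ with conditional probability at most $2\sqrt\kappa$. For large $n$, the expected number of sites first visited later is at most $2\sqrt\kappa\,r_n$.

(d) The range is determined by its tree of first entrances, each edge being labelled by the step that created it. There are at most $4^k$ rooted plane trees with $k$ vertices. Coding the labels according to $\mu$, we get
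\[
H(R_n)\le\ln(n+1)+r_n\ln4+\sum_{t=1}^n\E[-\ln\mu(X_t);\,S_t\notin R_{t-1}].
\]
The summands tend to $0$, because $q_t\to0$ and $H(X_1)<\infty$.
\end{proof}

Given a colouring and a finite set $V$, let $\iota(V)$ be minus the logarithm of the $\eta$-probability of the observed pattern $\xi_V$. It increases with $V$. When $V$ is random, $\iota(V)$ means this function evaluated at $V$.

\begin{lem}\label{l:info}
Let $S$ be recurrent, let $(\omega,y)$ have law $\bP$, and let $\alpha$ use $k$ colours.
\begin{enumerate}
\item[(a)] If $\overline h>h(Y)$, then $\E\iota(R_n)\le\overline h\,r_n$ for all large $n$.
\item[(b)] Let $0<\delta<1$. Let $V$ be any random subset of $R_n$, possibly depending on $\xi$ and on further randomness, with $\E|R_n\setminus V|\le\delta r_n$. Then
\[
\E\iota(V)\ge\big(h(\alpha)-\delta-\delta\ln(k/\delta)\big)r_n .
\]
\end{enumerate}
\end{lem}

\begin{proof}
(a) Choose $F$ with $H(\xi_F)<\overline h|F|$. For a fixed finite set $R$, the sets $xF$ with $x\in RF^{-1}$ cover each point of $R$ exactly $|F|$ times. Shearer's inequality gives $H(\xi_R)\le|RF^{-1}|H(\xi_F)/|F|$. Since $R_n$ is independent of $\xi$, the claim follows from Lemma \ref{l:range}(b).

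(b) For fixed $D\subset R$ we have $\E\exp(\iota(R)-\iota(R\setminus D))\le k^{|D|}$. Therefore
\[
\E\sum_{D\subset R}\exp\Big(\iota(R)-\iota(R\setminus D)-|D|\ln(k/\delta)-\delta|R|\Big)
\le(1+\delta)^{|R|}\exp(-\delta|R|)\le1 .
\]
By independence this remains true for $R=R_n$. Keep only the term $D=R_n\setminus V$, apply Jensen's inequality, and use $\E\iota(R_n)\ge h(\alpha)r_n$.
\end{proof}

The next lemma turns the entropy bound into a counting bound that holds at most times simultaneously.

\begin{lem}\label{l:tame}
Suppose that $H(S_n)=O(n^a)$, and let $c>a>0$. There are finite sets $K_j\subset G$ with $\ln|K_j|=O(2^{cj})$ and with the following property. For every $\varepsilon>0$ there are an integer $j_0$ and a random set of \emph{tame} times, containing each $t\ge0$ with probability at least $1-\varepsilon$, such that for all $j\ge j_0$,
\[
S_s^{-1}S_t\in K_j\ \text{ if $s\le t\le s+2^j$ and $s,t$ are tame},\qquad
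S_t\in K_j\ \text{ if $t<2^j$ and $t$ is tame}.
\]
\end{lem}

\begin{proof}
Let $D_j$ be the set of $x$ such that $\Pp(S_k=x)\ge\exp(-2^{cj})$ for some $0\le k\le2^j$. Then $e\in D_j$ and $|D_j|\le(2^j+1)\exp(2^{cj})$. By Markov's inequality,
\[
\Pp(S_k\notin D_j)\le 2^{-cj}H(S_k)=O(2^{(a-c)j})\qquad\text{for } k\le2^j.
\]
Write $t^{(j)}=2^j\lfloor t/2^j\rfloor$. Call $t$ tame if $S_{t^{(j)}}^{-1}S_t$ and $S_t^{-1}S_{t^{(j)}+2^j}$ lie in $D_j$ for all $j\ge j_0$. This has probability at least $1-\varepsilon$ when $j_0$ is large. If $s\le t\le s+2^j$, then $t^{(j)}$ equals $s^{(j)}$ or $s^{(j)}+2^j$. So we may take $K_j=(D_j\cup D_j^{-1})^2$.
\end{proof}

We now construct the set of times at which the walk will be sampled. A \emph{dyadic interval of level $j$} is an interval $[i2^j,(i+1)2^j)$.

\begin{lem}\label{l:sample}
Let $S$ be recurrent with $u_n=O(n^{-b})$, and let $0<\gamma<b<1$. For every $\delta>0$ there are $\varepsilon>0$ and $M<\infty$ such that, for all large $N$, there is a random set $\Lambda\subset[0,N]$ with the following properties.
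\begin{enumerate}
\item[(a)] If $2^j\le2N$, then $\Lambda$ meets at most $M2^{-\gamma j}r_N$ dyadic intervals of level $j$.
\item[(b)] Let $B\subset[0,N]$ be a random set with $\E|B|\le\varepsilon N$. If $\Lambda$ is independent of the pair $(S,B)$, then
\[
\E\big|R_N\setminus\{S_t:t\in\Lambda\setminus B\}\big|\le\delta r_N .
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $2^{v-1}\le N<2^v$. Call a binary digit position $i\in[0,v)$ \emph{free} if $\lfloor\gamma(i+1)\rfloor>\lfloor\gamma i\rfloor$. There are $\lfloor\gamma j\rfloor$ free positions below $j$. Choose the digits in the other positions uniformly at random, and let $\mathcal C$ be the set of all integers in $[0,2^v)$ with those digits. Each $t<2^v$ lies in $\mathcal C$ with probability
\[
p=2^{\lfloor\gamma v\rfloor-v}.
\]
For $j\le v$, the set $\mathcal C$ meets exactly $2^{\lfloor\gamma v\rfloor-\lfloor\gamma j\rfloor}$ dyadic intervals of level $j$, and it has $2^{\lfloor\gamma j\rfloor}$ points in each of them. Since $\gamma<b$, it follows that
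\begin{equation}\label{e:mult}
\sum_{t\in\mathcal C}u_{|t-s|}\le1+C'\sum_{j\ge0}2^{(\gamma-b)j}\le C\qquad\text{for all } s\in\mathcal C,
\end{equation}
where $C$ does not depend on $N$.

Let $M_0\ge1$ be a constant to be chosen, and put $J=\lceil M_0/(pg_N)\rceil$. Since $pg_N=O(N^{\gamma-b})\to0$, we have $J\le2M_0/(pg_N)$ for large $N$. Take independent copies $\mathcal C_1,\dots,\mathcal C_J$ of $\mathcal C$, and set
\[
\Lambda=(\mathcal C_1\cup\dots\cup\mathcal C_J)\cap[0,N].
\]
This set meets at most $4JpN2^{-\gamma j}\le8M_02^{-\gamma j}N/g_N$ dyadic intervals of level $j$. By Lemma \ref{l:range}(a), part (a) holds with $M=8M_0$.

For (b) we may realize $\mathcal C_1,\dots,\mathcal C_J$ independently of $(S,B)$. Let $\ell^*(x)$ be the number of visits to $x$ at times in $[0,N]\setminus B$. Fix $0<\kappa<1/2$ and split $R_N$ into three classes.

First, the sites with $\ell_N(x)\le2\kappa g_N$ have expected number at most $6\sqrt\kappa\,r_N$, by Lemma \ref{l:range}(c).

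Second, a site with $\ell_N(x)>2\kappa g_N$ and $\ell^*(x)<\kappa g_N$ is visited at more than $\kappa g_N$ times of $B$. The expected number of such sites is at most $\varepsilon N/(\kappa g_N)\le\varepsilon r_N/\kappa$.

Third, suppose that $\ell^*(x)\ge\kappa g_N$. Let $n_i(x)$ count the visits to $x$ at times in $\mathcal C_i\cap[0,N]\setminus B$. Given $(S,B)$, the $n_i(x)$ are i.i.d.\ with mean $p\ell^*(x)$. By Chebyshev's inequality, they all vanish with conditional probability at most
\[
\frac{\E[n_1(x)^2\mid S,B]}{Jp^2\kappa^2g_N^2}.
\]
The sum $\sum_xn_1(x)^2$ is at most the number of pairs $s,t\in\mathcal C_1\cap[0,N]$ with $S_s=S_t$. By \eqref{e:mult}, its expectation is at most $Cp(N+1)$. So the expected number of missed sites in this class is at most
\[
\frac{C(N+1)}{Jp\kappa^2g_N^2}\le\frac{C}{M_0\kappa^2}\,r_N .
\]
Now choose $\kappa$ small, and then $\varepsilon$ small and $M_0$ large.
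\end{proof}

The last lemma expresses a Kakutani factor through a time change and a finite code. For an ordinary factor map one can take $\sigma(s)=s$ and $L=1$.

\begin{lem}\label{l:match}
Suppose that $T'=T'_{Y'}$ is a Kakutani factor of $T=T_Y$ with ratio $\lambda$. On one probability space there are $z=(\omega,y)$ with law $\bP$, $z'=(\omega',y')$ with law $\bP'$, and a non-decreasing map $\sigma:\N\to\N$ with $\sigma(s)/s\to1/\lambda$ almost surely, such that the following holds.

For every $\varepsilon>0$ there is an integer $L$ with this property. For every integer $m\ge1$ and every colouring $\alpha'$ of $Y'$, there are an integer $\rho$, a colouring $\alpha$ of $Y$, deterministic functions $\phi_0,\dots,\phi_{L-1}$, and a random set $V\subset\N$ whose density is almost surely a constant larger than $1-\varepsilon$, such that
\begin{enumerate}
\item[(a)] $\sigma$ is at most $L$-to-one on $V$, and $\sigma(s')-\sigma(s)\le L(s'-s)$ for $s\in V$ and $s'>s$;
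\item[(b)] for each $s\in V$ there is an index $i(s)<L$ with
\[
\big((S'_s)^{-1}S'_{s+j},\ \xi'(S'_{s+j})\big)_{0\le j<m}
=\phi_{i(s)}\big(X_{\sigma(s)-\rho},\dots,X_{\sigma(s)+\rho},\ \xi(S_{\sigma(s)})\big).
\]
\end{enumerate}
\end{lem}

\begin{proof}
Let $\Phi:A\to A'$ be the factor map between the first return maps. We use the shift-coupling theorem \cite{AT}. It says that if two probability measures agree on the $T'$-invariant sets, then they have a coupling $(w',z')$ with $T'^iw'=T'^{i'}z'$ for some random $i,i'\ge0$.

Take $z$ with law $\bP$, and let $w'$ be the image under $\Phi$ of the first point of its forward orbit in $A$. The law of $w'$ is absolutely continuous with respect to the ergodic measure $\bP'$, so the theorem applies. We obtain $z'$ with law $\bP'$ and random times $t_0,s_0\ge0$ such that $T^{t_0}z\in A$ and $\Phi(T^{t_0}z)=T'^{s_0}z'$.

Let $t_0<t_1<\cdots$ and $s_0<s_1<\cdots$ be the subsequent visits of the two orbits to $A$ and $A'$. Put $w_k=T^{t_k}z$, so that $\Phi(w_k)=T'^{s_k}z'$. Define
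\[
\sigma(s)=t_k,\qquad i(s)=s-s_k\qquad\text{for } s_k\le s<s_{k+1},
\]
and $\sigma(s)=0$ for $s<s_0$. For $w\in A$, let $\varphi(w)$ be the return time of $w$ to $A$, and $\varphi'(w)$ the return time of $\Phi(w)$ to $A'$. Almost surely $w_0$ avoids any given null set, so the ergodic theorem for $T_A$ applies to $(w_k)$. With Kac's formula it gives $t_k/k\to1/\bP(A)$ and $s_k/k\to1/\bP'(A')$. Hence $\sigma(s)/s\to1/\lambda$.

The sets
\[
A_L=\Big\{w\in A:\ \varphi'(w)\le L,\ \ \sum_{i<k}\varphi(T_A^iw)\le Lk\ \text{ for all } k\ge1\Big\}
\]
increase to $A$ modulo a null set. Choose $L$ with $\int_{A_L}\varphi'\,d\bP>(1-\varepsilon)\int_A\varphi'\,d\bP$.

For $w\in A$ and $i<L$, let $\Xi_i(w)$ be the vector $(S'_j,\xi'(S'_j))_{0\le j<m}$ evaluated at $T'^i\Phi(w)$. It takes countably many values. As $\rho$ grows and $\alpha$ is refined, the variables $(X_{-\rho},\dots,X_\rho,\alpha(y))$ generate the $\sigma$-algebra of $\Omega\times Y$. So we can choose $\rho$, $\alpha$ and a set $A_*\subset A_L$ on which every $\Xi_i$ is a function $\phi_i$ of these variables, and for which still
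\[
\int_{A_*}\varphi'\,d\bP>(1-\varepsilon)\int_A\varphi'\,d\bP .
\]
Let $V$ be the union of the intervals $[s_k,s_{k+1})$ with $w_k\in A_*$. Its density is the ratio of these two integrals. Property (a) follows from the definition of $A_L$, and property (b) from that of $A_*$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Since $S'$ is recurrent, $b\le1$. Decreasing $b$ if necessary, we fix exponents
\[
a<c<\gamma<b<1 .
\]
We may assume $\underline h>0$. Choose a colouring $\alpha'$ of $Y'$, with $k'$ colours, such that $h(\alpha')>\underline h$. Then choose $0<\delta<1/2$ with
\begin{equation}\label{e:delta}
(1-2\delta)\big(h(\alpha')-2\delta-\delta\ln(k'/\delta)\big)\ge\underline h .
\end{equation}
Put $N=\lfloor(1-\delta)\lambda n\rfloor$. We work with the coupling of Lemma \ref{l:match}.

\medskip\noindent\textbf{Step 1: the constants.}
They are chosen in the following order, and $n\to\infty$ last.
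\begin{itemize}
\item Lemma \ref{l:sample}, applied to $S'$ and $\delta$, gives $\varepsilon$ and $M$.
\item Lemma \ref{l:match}, applied with $\varepsilon/4$, gives $L$.
\item Lemma \ref{l:tame} gives sets $K_j\subset G$ and $K'_j\subset G'$. We take its error probability so small that, for large $n$,
\begin{equation}\label{e:tame}
\E\#\{s\le N\text{ not tame for }S'\}+L\,\E\#\{t\le n\text{ not tame for }S\}\le\varepsilon N/4 .
\end{equation}
Let $j_0$ serve for both walks.
\item We take $m=2^{j_1}$, with $j_1\ge j_0$ large enough for \eqref{e:record} below.
\item Lemma \ref{l:match} now gives $\rho$, $\alpha$, the functions $\phi_i$ and the set $V$.
\end{itemize}

\noindent\textbf{Step 2: steps that are independent of the coloured range.}
Let $U=(R'_N,\xi'_{R'_N})$. By Lemma \ref{l:range}(a) and (d),
\[
H(U)\le H(R'_N)+r'_N\ln k'=o(n).
\]
Marton's inequality \cite{Ma} says that any probability measure $\nu$ on $G^l$ can be coupled with $\mu^l$ so that the expected number of differing coordinates is at most $\sqrt{lD(\nu\|\mu^l)/2}$. Here $D$ is relative entropy. Apply this to the conditional law of $(X_t)_{-\rho\le t\le n+\rho}$ given $U$. The expected relative entropy is a mutual information with $U$, so it is at most $H(U)$. By Jensen's inequality we obtain a sequence $\tilde X=(\tilde X_t)_{-\rho\le t\le n+\rho}$ which is \emph{independent of $U$} and satisfies
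\begin{equation}\label{e:marton}
\E\#\{t:\tilde X_t\ne X_t\}=o(n).
\end{equation}

\noindent\textbf{Step 3: good times.}
Call $s\in[0,N]$ \emph{good} if
\begin{itemize}
\item $s\in V$ and $\sigma(s)\le n$;
\item $s$ is tame for $S'$ and $\sigma(s)$ is tame for $S$;
\item $\tilde X_t=X_t$ whenever $|t-\sigma(s)|\le\rho$.
\end{itemize}
Let $B$ be the set of the other times in $[0,N]$. Since $\sigma(N)/n\to1-\delta$, the first condition excludes at most $\varepsilon N/4+o(n)$ times in expectation. Recall that $\sigma$ is at most $L$-to-one on $V$. So the second condition excludes at most $\varepsilon N/4$ further times, by \eqref{e:tame}, and the third at most $L(2\rho+1)\,o(n)$, by \eqref{e:marton}. Thus $\E|B|\le\varepsilon N$ for large $n$.

Take $\Lambda$ from Lemma \ref{l:sample}, independent of everything constructed so far.

\medskip\noindent\textbf{Step 4: a record of small entropy.}
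Consider the dyadic intervals of length $m$ that meet $\Lambda$. If such an interval contains a good time, call its first good time an \emph{anchor}. Let $Q$ be the list of the tuples
\[
\big(s,\ i(s),\ \sigma(s),\ S'_s,\ S_{\sigma(s)}\big),\qquad s\text{ an anchor}.
\]
We count the possible values of $Q$ given $\Lambda$. Below, $C_1$, $C_2$ and $C_3$ do not depend on $m$ or $n$. Let $2^{v-1}\le N<2^v$.

First specify which intervals contain an anchor. This leaves two choices for each level $j_1$ interval that meets $\Lambda$.

Next let $s<s'$ be consecutive anchors, and let $j>j_1$ be the level of the smallest dyadic interval containing both. This level is determined by the choices just made. We have
\[
0\le\sigma(s')-\sigma(s)\le L2^j,\qquad S'_{s'}\in S'_sK'_j,\qquad S_{\sigma(s')}\in S_{\sigma(s)}K_{j+L}.
\]
Given the tuple at $s$, the number of possible tuples at $s'$ is therefore at most
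\[
mL\,(L2^j+1)\,|K'_j|\,|K_{j+L}|\le\exp(C_12^{cj}).
\]
Likewise there are at most $\exp(C_12^{cv})$ possibilities for the first tuple, by the last assertion of Lemma \ref{l:tame} and because $n=O(2^v)$.

A dyadic interval is the smallest common interval of at most one pair of consecutive anchors, and in that case it meets $\Lambda$. So Lemma \ref{l:sample}(a) gives
\begin{equation}\label{e:record}
H(Q\mid\Lambda)\le C_2\sum_{j=j_1}^v2^{cj}\,M2^{-\gamma j}r'_N\le C_3Mm^{c-\gamma}r'_N\le\delta r'_N,
\end{equation}
provided that $m$ was chosen large enough.

The set $\Delta=\{S_{\sigma(s)}:s\text{ an anchor}\}$ is determined by $Q$ and contained in $R_n$. Given $Q$, we code $\xi_\Delta$ according to the $\eta$-distribution of patterns on $\Delta$. Gibbs' inequality and Lemma \ref{l:info}(a) give, for large $n$,
\begin{equation}\label{e:colours}
H(\xi_\Delta\mid Q)\le\E\iota(\Delta)\le\E\iota(R_n)\le\overline h\,r_n .
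\end{equation}

\noindent\textbf{Step 5: the entropy inequality.}
Put $W=(\tilde X,\Lambda,Q,\xi_\Delta)$. The pair $(\tilde X,\Lambda)$ is independent of $U$. Hence \eqref{e:record} and \eqref{e:colours} bound the mutual information of $U$ and $W$:
\begin{equation}\label{e:upper}
I(U;W)=I(U;Q,\xi_\Delta\mid\tilde X,\Lambda)\le\delta r'_N+\overline h\,r_n .
\end{equation}

For an anchor $s$, the index $i(s)$ and all the arguments of $\phi_{i(s)}$ in Lemma \ref{l:match}(b) can be read from $W$. So can $S'_s$. Therefore $W$ determines the set
\[
\Delta'=\{S'_{s+j}:\ s\text{ an anchor},\ 0\le j<m,\ s+j\le N\}\subset R'_N
\]
together with the pattern $\xi'_{\Delta'}$. Given $W=w$, the variable $U$ is confined to the event that $R'_N$ contains this particular set and that $\xi'$ shows this particular pattern on it. The unconditional probability of that event is at most $\exp(-\iota'(\Delta'))$. So the relative entropy of the conditional law of $U$ with respect to its unconditional law is at least $\iota'(\Delta')$. Averaging over $w$ gives $I(U;W)\ge\E\iota'(\Delta')$.

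The set $\Delta'$ contains $S'_t$ for every $t\in\Lambda\setminus B$. By Lemma \ref{l:sample}(b), $\E|R'_N\setminus\Delta'|\le\delta r'_N$. Lemma \ref{l:info}(b) now yields
\[
I(U;W)\ge\big(h(\alpha')-\delta-\delta\ln(k'/\delta)\big)r'_N .
\]
Finally $r'_N\ge(1-2\delta)r'_{\lambda n}$ for large $n$, by Lemma \ref{l:range}(a). Together with \eqref{e:upper} and \eqref{e:delta}, this gives $\underline h\,r'_{\lambda n}\le\overline h\,r_n$.
\end{proof}

\section{Proof of Theorem \ref{t:class}}\label{s:class}

We first identify the ratio of a Kakutani equivalence.

\begin{lem}\label{l:ratio}
If $S$ is recurrent, then $T_Y$ has entropy $H(X_1)$. If $S'$ is also recurrent and $T'_{Y'}$ is Kakutani equivalent to $T_Y$, then the ratio is $\lambda=H(X_1)/H(X'_1)$.
\end{lem}

\begin{proof}
For a colouring with $k$ colours, the entropy of $(X_t,\xi(S_t))_{1\le t\le n}$ lies between $nH(X_1)$ and $nH(X_1)+r_n\ln k$. So this process has entropy rate $H(X_1)$. As the colouring is refined, these processes generate the whole $\sigma$-algebra, which proves the first claim. By Abramov's formula, the first return map to $A$ has entropy $H(X_1)/\bP(A)$. This proves the second.
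\end{proof}

\begin{proof}[Proof of Theorem \ref{t:class}]
(1) Apply Theorem \ref{t:main} with $S'$ having the same law as $S$. The ratio is $1$ for a factor map, and also for a Kakutani equivalence, by Lemma \ref{l:ratio}. Hence $h(Y')\le h(Y)$. For an equivalence we may exchange $Y$ and $Y'$.

(2) The group is amenable, and it is infinite because $u_n\to0$. By the theorem of Ornstein and Weiss \cite{OW}, two i.i.d.\ sceneries of equal entropy are isomorphic as $G$-actions. Then $T_Y$ and $T_{Y'}$ are isomorphic, hence Kakutani equivalent. The remaining implication is (1).

(3) The fair two-shift is the random walk on $\Z/2\Z$ with uniform steps, in the one-point scenery. This walk is recurrent, the entropy of its position is bounded, and its range has at most two points. Suppose that $T_Y$ is a Kakutani factor of the two-shift. Theorem \ref{t:main} then shows that $\underline h\,r_{\lambda n}$ is bounded above whenever $\underline h<h(Y)$. Since $r_n\to\infty$, it follows that $h(Y)=0$.
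\end{proof}

\section{Proof of Theorem \ref{t:lattice}}\label{s:lattice}

\begin{proof}[Proof of (1)]
Every walk whose steps generate $\Z^d$ satisfies $u_n=O(n^{-d/2})$; see \cite[Section 7]{Sp}. Gibbs' inequality, for the law proportional to $(1+|x|)^{-d-1}$, gives
\[
H(S_n)\le C+(d+1)\E\ln(1+|S_n|).
\]
Moreover
\[
\E\ln(1+|S_n|)\le\ln n+\E\max_{1\le i\le n}\ln(1+|X_i|)\le\ln n+(nm_p)^{1/p}.
\]
So \eqref{e:H} holds with $a=1/p$ and $b=d/2$.
\end{proof}

For (2) we use Ornstein's theory \cite{Or} in the following form. Let $\bar d$ denote the minimal expected fraction of disagreements in a coupling of two sequences. Suppose that $(Z_t)$ is a stationary ergodic process on a countable alphabet, and that
\begin{equation}\label{e:vwb}
\liminf_{n\to\infty}\ \E\,\bar d\Big(\text{law of }(Z_t)_{1\le t\le n}\text{ given }(Z_t)_{t\le0},\ \text{law of }(Z_t)_{1\le t\le n}\Big)=0 .
\end{equation}
Then the process is isomorphic to a Bernoulli shift. Indeed, for each $f$ with finitely many values, the process $(f(Z_t))$ is very weak Bernoulli and hence Bernoulli, and an increasing limit of Bernoulli factors is Bernoulli.

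The idea is that a rare, very long jump can take the walk to a fresh sample of the scenery, even when the whole scenery is known.

\begin{proof}[Proof of (2)]
Let $\nu_j$ be uniform on $[-N_j,N_j]^d\cap\Z^d$, and let $\mu$ be proportional to $\sum_{j\ge0}\nu_j/t_j$. Here $N_0=t_0=1$, and the integers $t_j\ge2t_{j-1}$ and $N_j$ are chosen inductively. We say that a step drawn from $\nu_j$ has \emph{type} $j$. A step has type $j$ with probability at least $1/(2t_j)$, and type at least $j$ with probability at most $2/t_j$.

Let $\mu_j$ be the law of a step conditioned to have type less than $j$. It depends only on earlier choices. It is symmetric and finitely supported, so it is recurrent. Its expected range $r^{(j)}_n$ is $O(\sqrt n)$ if $d=1$, and $o(n)$ if $d=2$. Put
\[
k_j=jt_j,\qquad n_j=j^2t_j,\qquad N_j=\big\lceil\exp\big(j^4r^{(j)}_{n_j}\big)\big\rceil .
\]
Let $p_j=2-1/j$ if $d=1$, and $p_j=1$ if $d=2$. We can choose $t_j$ so large that
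\[
t_j^{-1}\ln^{p_j}(1+2N_j)\le2^{-j}\qquad\text{and}\qquad\sum_{n\le t_j/4}\mu_j^{*n}(0)\ge j .
\]
The first condition gives the stated moments, and hence also $H(X_1)<\infty$. With probability at least $1/2$, the first $\lfloor t_j/4\rfloor$ steps all have type less than $j$. So the second condition gives $\sum_nu_n\ge j/2$ for every $j$, and the walk is recurrent.

Fix an i.i.d.\ scenery with colour set $\mathsf A$ and one-site law $\pi$, and let $Z_t=(X_t,\xi(S_t))$. Let
\[
R=\{S_t-S_{k_j}:k_j<t\le n_j\}.
\]
Among these steps, on average at most $2j^2$ have type at least $j$. Between such steps the walk has step law $\mu_j$. Hence $\E|R|\le3j^2r^{(j)}_{n_j}$, and
\begin{equation}\label{e:smallR}
\Pp(|R|>j^{-1}\ln N_j)\le3/j .
\end{equation}

Let $\mathcal E$ be the event that one of the first $k_j$ steps has type $j$. Its probability is at least $1-\exp(-j/2)$, and
\[
w(x):=\Pp(S_{k_j}=x\mid\mathcal E)\le1/N_j\qquad\text{for all } x .
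\]
Fix the steps at times $k_j+1,\dots,n_j$, and hence $R$. Given $\xi$ and $\mathcal E$, a pattern $\zeta\in\mathsf A^R$ is seen on $S_{k_j}+R$ with probability
\[
f_\zeta=\sum_xw(x)\,1\{\xi(x+\cdot)=\zeta\text{ on }R\}.
\]
As a function of $\xi$, this has mean $\pi^R(\zeta)$. The terms for $x$ and $x'$ are independent unless $x-x'\in R-R$, so its variance is at most $|R|^2/N_j$. Therefore
\[
\E\sum_\zeta|f_\zeta-\pi^R(\zeta)|\le|\mathsf A|^{|R|}\,|R|\,N_j^{-1/2}.
\]
The right side tends to $0$ as $j\to\infty$, uniformly over $|R|\le j^{-1}\ln N_j$.

By \eqref{e:smallR}, and since $\Pp(\mathcal E)\to1$, the law of $(Z_t)_{k_j<t\le n_j}$ given $\xi$ approaches its unconditional law in expected total variation. Conditioning also on $(X_t)_{t\le0}$ changes nothing, and these steps together with $\xi$ determine $(Z_t)_{t\le0}$. By convexity, the same convergence holds given $(Z_t)_{t\le0}$. Since $k_j/n_j=1/j$, this proves \eqref{e:vwb}. So $T_Y$ is Bernoulli, and its entropy is $H(X_1)$ by Lemma \ref{l:ratio}.
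\end{proof}

\section{Some Related Results}\label{s:rel}

\subsection{Walks of finite variance}

Theorem \ref{t:main} also distinguishes systems built from different walks.

\begin{thm}
Consider centred walks on $\Z^d$, $d\in\{1,2\}$, with finite covariance matrix $\Sigma$, in sceneries $Y$ with $0<h(Y)<\infty$. Within this class, the dimension $d$ and the number
\[
\frac{h(Y)\sqrt{\det\Sigma}}{H(X_1)^{d/2}}
\]
are invariants of Kakutani equivalence.
\end{thm}

\begin{proof}
These walks are recurrent, and they satisfy $H(S_n)=O(\ln n)$ and $u_n=O(n^{-1/2})$. If two such systems are Kakutani equivalent, apply Theorem \ref{t:main} in both directions. With Lemma \ref{l:ratio} this gives
\[
h(Y)\,r_n\sim h(Y')\,r'_{\lambda n},\qquad\lambda=H(X_1)/H(X'_1).
\]
It remains to insert the classical asymptotics \cite{JP}: $r_n\sim\sqrt{8\Sigma n/\pi}$ for $d=1$, and $r_n\sim2\pi\sqrt{\det\Sigma}\,n/\ln n$ for $d=2$.
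\end{proof}

We do not know whether these invariants are complete for i.i.d.\ sceneries when the walk is allowed to vary.

\subsection{A characterization of recurrence}

The main characterization of recurrence in \cite{CXZ} has the following counterpart, which depends only on the isomorphism class of a process.

\begin{thm}
Suppose that $S$ satisfies \eqref{e:H}, and let $\xi$ be a non-constant i.i.d.\ field with finitely many colours. Then the following are equivalent: $S$ is transient; the process $Z_n=(X_n,\xi(S_n))$ is Bernoulli; this process is loosely Bernoulli.
\end{thm}

\begin{proof}
If $S$ is recurrent, the process is not loosely Bernoulli, by Theorem \ref{t:class}(3). For transient $S$ we recall the argument of \cite{HS}. Resample the colours on $\{S_k:k\le0\}$ independently. The sequence of observations at positive times keeps its law and becomes independent of $(Z_t)_{t\le0}$. The observation at time $n$ changes only if $S_n=S_k$ for some $k\le0$. This has probability at most $\sum_{i\ge n}u_i$, which tends to $0$. So \eqref{e:vwb} holds.
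\end{proof}

By Theorem \ref{t:lattice}, this dichotomy holds on $\Z$ and $\Z^2$ under a logarithmic moment of any order greater than $2/d$, with no hypothesis on self-intersections. It fails for some symmetric walks of finite entropy.

\end{document}
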